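\documentclass[a4paper,12pt]{amsart}
\usepackage{microtype,mathtools,amssymb,a4wide,hyperref}
\usepackage[utf8]{inputenc}

\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\FS}{\omega_{\mathrm{FS}}}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Var}{Var}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]

\begin{document}

\title[A sharp transport inequality for $\beta$-ensembles]{A sharp transport inequality for $\beta$-ensembles on projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Talagrand inequality, with no loss in the number of particles, for the $\beta$-ensembles with $\beta\le 2$ on any projective manifold. The constant is optimal on projective spaces, in particular for the spherical ensemble. We deduce Gaussian concentration for all symmetric Lipschitz observables and, for every $\beta>0$, the optimal rate of equidistribution in the quadratic Wasserstein distance.
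\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Talagrand's inequality \cite{Tal96} says that the standard Gaussian measure $\gamma$ on $\R^N$ satisfies
\[
W_2(\nu,\gamma)^2\le 2H(\nu|\gamma)
\]
for every probability measure $\nu$. Here $W_2$ is the quadratic Wasserstein distance and $H(\nu|\gamma)=\int\log\frac{d\nu}{d\gamma}\,d\nu$ is the relative entropy, which is $+\infty$ if $\nu$ has no density. The constant does not depend on $N$, and this yields dimension-free concentration for all Lipschitz functions. Log-gases on the real line with a quadratic potential behave in the same way, because their energy is convex on ordered configurations, see \cite{CL20}. This convexity is lost when the particles are complex, and the problem is then to find functional inequalities that do not deteriorate with the number of particles. In the plane it was considered in \cite{BCF18}, and the optimal Poincar\'e inequality for the Ginibre ensemble has recently been obtained in \cite{Cha26}.

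We study this problem for the $\beta$-ensembles on compact complex manifolds \cite{Ber14}, in any dimension. Let $X\subset\CP^m$ be a compact connected complex submanifold of dimension $n\ge1$, and let $dV$ be a smooth positive volume form on $X$ of mass one. Let $L$ be a holomorphic line bundle on $X$ with a smooth Hermitian metric. Locally, $\|s\|^2=|s|^2e^{-\phi}$ and $dV$ has density $e^{-\chi}$, and we write
\[
\Theta=\ddb\phi,\qquad \Ric(dV)=\ddb\chi .
\]
We always assume that $\Theta\ge0$ and that $N=\dim H^0(X,L)\ge1$. Given a basis $s_1,\dots,s_N$ of $H^0(X,L)$ which is orthonormal in $L^2(dV)$, the $\beta$-ensemble is the probability measure on $X^N$ defined by
\[
d\mu_\beta=\frac1{Z_\beta}\|S\|^\beta\,dV^{\otimes N},\qquad S(x_1,\dots,x_N)=\det\big(s_j(x_i)\big)_{i,j}.
\]
For $\beta=2$ it is a determinantal process and $Z_2=N!$. If $X=\CP^1$ and $L=\mathcal O(k)$, with the rotation invariant metric and volume, then $\mu_\beta$ is the Coulomb gas of $k+1$ charges on the sphere, and $\mu_2$ is the spherical ensemble of random matrix theory \cite{Kri09}. If $n\ge2$, the interaction is in general not a sum over pairs of particles.

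The transport cost that we use comes from the ambient space. For $x\in\CP^m$, let $\hat x\in\C^{m+1}$ be a unit vector representing $x$. The form $\FS=\ddb\log|\xi|^2$ defines the Fubini--Study distance $d$, normalized by $\cos d(x,y)=|\langle\hat x,\hat y\rangle|$. Calabi's diastasis is
\[
c(x,y)=-\log|\langle\hat x,\hat y\rangle|^2\in[0,+\infty],
\]
and it satisfies $c\ge d^2$. For $x,y\in X^N$ we put $c_N(x,y)=\sum_i c(x_i,y_i)$ and $d_N(x,y)^2=\sum_i d(x_i,y_i)^2$. For two probability measures on $X^N$ we define
\[
\mathcal T_N(\nu_0,\nu_1)=\inf_\pi\int c_N\,d\pi,
\]
where $\pi$ runs over their couplings. A function or a measure on $X^N$ is called \emph{symmetric} if it is invariant under permutations of the particles.

Our main result is the following one.

\begin{thm}\label{thm:main}
Let $0<\beta\le2$ and $\rho>0$ be such that
\begin{equation}\label{eq:curv}
\frac\beta2\,\Theta+\Ric(dV)\ge\rho\,\FS\quad\text{on }X.
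\end{equation}
Then any two symmetric probability measures $\nu_0,\nu_1$ on $X^N$ satisfy
\begin{equation}\label{eq:transport}
\rho\,\mathcal T_N(\nu_0,\nu_1)\le H(\nu_0|\mu_\beta)+H(\nu_1|\mu_\beta).
\end{equation}
In dual form, if $f,g$ are continuous symmetric functions on $X^N$ with $f(x)+g(y)\le\rho\,c_N(x,y)$ for all $x,y$, then
\begin{equation}\label{eq:dual}
\int e^f\,d\mu_\beta\int e^g\,d\mu_\beta\le1 .
\end{equation}
\end{thm}

For $X=\CP^n$ and $L=\mathcal O(k)$, with the invariant metric and volume, \eqref{eq:curv} holds with
\begin{equation}\label{eq:rho}
\rho=\frac{\beta k}2+n+1 .
\end{equation}
When $k=0$ there is a single particle, and \eqref{eq:dual} is the Blaschke--Santal\'o inequality for circled bodies in $\C^{n+1}$. For the transport forms of that inequality see \cite{Fat18,Kol20,FGSZ24}. Inequalities of the type \eqref{eq:dual} go back to \cite{Mau91}, and the duality defined by the diastasis is studied in \cite{BCKR20}.

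The proof follows the argument of Cordero-Erausquin \cite{Cor02}, who derived Santal\'o's inequality from complex interpolation, and it relies on Berndtsson's theorem on the curvature of direct images \cite{Bern09}. Berman \cite{Ber19} has used such positivity results to obtain sharp bounds for the linear statistics of two-dimensional Coulomb gases with $\beta\le2$. Two facts allow us to treat arbitrary symmetric functions in any dimension. The Segre embedding turns $c_N$ into the diastasis of a single projective space, and the line spanned by $S$ is an orthogonal summand of the space of sections for every symmetric weight.

Assume now that $L$ is positive, that is, $\Theta>0$. We denote by $N_k\asymp k^n$, $S_k$ and $\mu_{k,\beta}$ the objects associated with $L^k$. The distances $W_2$ on $X$ and on $X^{N_k}$ are taken with respect to the K\"ahler metric $\Theta$ and its product metric. In this setting all constants depend only on $X$, $dV$ and the Hermitian bundle $L$.

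\begin{thm}\label{thm:T2}
Let $L$ be positive. There is a constant $C>0$ such that, whenever $0<\beta\le2$ and $\beta k\ge C$, every symmetric probability measure $\nu$ on $X^{N_k}$ satisfies
\[
W_2(\nu,\mu_{k,\beta})^2\le\frac C{\beta k}\,H(\nu|\mu_{k,\beta}).
\]
\end{thm}

Thus the ensemble concentrates like a Gaussian measure whose coordinates fluctuate on the microscopic scale $(\beta k)^{-1/2}$. The next statement makes this explicit.

\begin{prop}\label{prop:conc}
Under the hypotheses of Theorem~\ref{thm:main}, let $F:X^N\to\R$ be symmetric. If $F$ is $1$-Lipschitz for $d_N$, then
\begin{equation}\label{eq:conc}
\mu_\beta\Big(F\ge\int F\,d\mu_\beta+t\Big)\le e^{-\rho t^2},\qquad t\ge0 .
\end{equation}
If $F$ is smooth, then, with the gradient taken in the metric induced by $\FS$,
\begin{equation}\label{eq:poincare}
\Var_{\mu_\beta}(F)\le\frac1{4\rho}\int|\nabla F|^2\,d\mu_\beta .
\end{equation}
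\end{prop}

As far as we know, Theorem~\ref{thm:T2} and \eqref{eq:conc} are new even for the spherical ensemble. Sub-Gaussian bounds on this scale were known for linear statistics, see for instance \cite{Ber19}. The inequality of \cite{PP14} applies to nonlinear observables when $\beta=2$, but it uses the Hamming distance and does not gain the factor $k$. The deviation estimates in \cite{CHM18,DN18,GZ19} control the distance from the empirical measure to equilibrium, up to an error in the exponent that grows with $N$.

Our last result is a stability estimate for the maximum of the determinant. Let
\[
m_x=\frac1{N_k}\sum_i\delta_{x_i},\qquad \sigma=\frac{\Theta^n}{\int_X\Theta^n}
\]
be the empirical measure of $x\in X^{N_k}$ and the equilibrium measure. Since the mean of $\|S_k\|^2$ is $N_k!$, the following theorem says that a configuration with an almost maximal determinant must be close to equilibrium.

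\begin{thm}\label{thm:stab}
Let $L$ be positive. There are constants $C,k_0>0$ such that for all $k\ge k_0$ and $x\in X^{N_k}$,
\[
\|S_k(x)\|^2\le N_k!\,\exp\Big(CN_k-\frac{kN_k}{C}\,W_2(m_x,\sigma)^2\Big).
\]
\end{thm}

It follows that $W_2(m_x,\sigma)$ is of order $k^{-1/2}$ for the $\beta$-ensembles with any $\beta>0$, and for the Fekete configurations, which are the maximizers of $\|S_k\|$. For the weaker distance $W_1$, this rate was found in \cite{CMMO18} when $\beta\ge1$ and in \cite{LO16} for Fekete points.

The constant \eqref{eq:rho} cannot be improved for any $n$, $k$ and $\beta\le2$. The symmetry assumption and some upper bound on $\beta$ are also necessary. We do not determine the largest admissible $\beta$, and we do not prove the logarithmic Sobolev inequality, which would be stronger than Theorem~\ref{thm:T2}.

Section~\ref{sec:interp} contains the complex analytic lemmas, and Section~\ref{sec:proofs} the proofs of the statements above. The consequences for the empirical measure and for the logarithmic energy are drawn in Section~\ref{sec:empirical}. Section~\ref{sec:sharp} gives the extremal measures and the counterexamples, and Section~\ref{sec:negative} extends Theorem~\ref{thm:main} to negative $\beta$.

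\section{On the interpolation of norms and weights}
\label{sec:interp}

Let $\|\cdot\|_+$ be a complex norm on $\C^M$, and let
\[
\|\eta\|_-=\sup\{|\langle\xi,\eta\rangle|:\|\xi\|_+\le1\}
\]
be its dual for the Hermitian product. For $\zeta$ in the unit circle $\T$, we write $\|\cdot\|_\zeta=\|\cdot\|_+$ on the upper half and $\|\cdot\|_\zeta=\|\cdot\|_-$ on the lower half. Integrals over $\T$ are taken with respect to normalized arc length, and $\xi\cdot\eta=\sum_j\xi_j\eta_j$. We fix $\delta>0$ such that
\[
\delta|\xi|\le\|\xi\|_\pm\le\delta^{-1}|\xi|,\qquad \xi\in\C^M .
\]

The first two lemmas express the classical fact that the complex interpolation space halfway between a norm and its dual is Euclidean, which is the starting point of \cite{Cor02}. We include the proofs because we need a smooth and equivariant version.

\begin{lemma}\label{lem:HB}
For every unit vector $z\in\C^M$ there is a holomorphic map $G:\D\to\C^M$ such that $|G|\le\delta^{-1}$, $z\cdot G(0)=1$, and, for almost every $\zeta\in\T$, the radial limit $G(\zeta)$ exists and satisfies
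\begin{equation}\label{eq:Gbound}
|\xi\cdot G(\zeta)|\le\|\xi\|_\zeta\quad\text{for all }\xi\in\C^M .
\end{equation}
\end{lemma}

\begin{proof}
Let $P:\C\to\C^M$ be a polynomial with $P(0)=\lambda z$, $\lambda\in\C$. Then $h(\tau)=\langle P(\tau),P(\bar\tau)\rangle$ is a holomorphic polynomial with $h(0)=|\lambda|^2$. For $\zeta\in\T\setminus\{\pm1\}$ the norms $\|\cdot\|_\zeta$ and $\|\cdot\|_{\bar\zeta}$ are dual to each other, so
\[
|h(\zeta)|^{1/2}\le\|P(\zeta)\|_\zeta^{1/2}\|P(\bar\zeta)\|_{\bar\zeta}^{1/2}\le\tfrac12\big(\|P(\zeta)\|_\zeta+\|P(\bar\zeta)\|_{\bar\zeta}\big).
\]
Since $|h|^{1/2}$ is subharmonic, we obtain
\[
|\lambda|\le\int_\T\|P(\zeta)\|_\zeta .
\]
Hence $P\mapsto\lambda$ is a linear functional of norm at most one on a subspace of $L^1(\T;\C^M)$, normed by the right-hand side. By the Hahn--Banach theorem, it is given by $P\mapsto\int_\T P\cdot G$ for some $G\in L^\infty(\T;\C^M)$ that satisfies \eqref{eq:Gbound} almost everywhere. In particular $|G|\le\delta^{-1}$. Taking $P(\tau)=\tau^l\xi$ with $l\ge1$, we see that the negative Fourier coefficients of $G$ vanish, so $G$ is the boundary value of a bounded holomorphic map. Taking $P\equiv z$, we get $z\cdot G(0)=1$.
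\end{proof}

\begin{lemma}\label{lem:Phi}
Let $\Gamma$ be a finite group of unitary maps preserving $\|\cdot\|_+$, and let $\varepsilon>0$. There is a smooth plurisubharmonic function $\Phi$ on $\D\times(\C^M\setminus\{0\})$ with the following properties:
\begin{enumerate}
\item[(a)] $\Phi(\tau,\lambda\gamma\xi)=\Phi(\tau,\xi)+\log|\lambda|^2$ for all $\lambda\in\C\setminus\{0\}$ and $\gamma\in\Gamma$;
\item[(b)] $\Phi(\tau,\xi)-\log|\xi|^2$ is bounded;
\item[(c)] $\Phi(0,\xi)\ge\log|\xi|^2-\varepsilon$;
\item[(d)] for almost every $\zeta\in\T$, the limit $\lim_{r\to1}\Phi(r\zeta,\xi)$ exists for all $\xi\neq0$ and is at most $\log\|\xi\|_\zeta^2+\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose unit vectors $z_1,\dots,z_J$ such that every unit vector is within distance $\delta(1-e^{-\varepsilon/2})$ of one of them, and let $G_1,\dots,G_J$ be given by Lemma~\ref{lem:HB}. For a positive integer $p$ with $\log(J|\Gamma|+1)\le p\varepsilon$, we define
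\[
\Phi(\tau,\xi)=\frac1p\log\Big((\delta|\xi|)^{2p}+\sum_{j=1}^J\sum_{\gamma\in\Gamma}|(\gamma\xi)\cdot G_j(\tau)|^{2p}\Big).
\]
The argument of the logarithm is positive, and it is a finite sum of squared moduli of holomorphic functions. Therefore $\Phi$ is smooth and plurisubharmonic. Property (a) is clear, and (b) follows from $|G_j|\le\delta^{-1}$. If $|\xi|=1$ and $z_j$ is the closest of the chosen vectors, then
\[
|\xi\cdot G_j(0)|\ge1-\delta^{-1}|\xi-z_j|\ge e^{-\varepsilon/2},
\]
which gives (c). Finally, $\Gamma$ also preserves $\|\cdot\|_-$. By \eqref{eq:Gbound}, at almost every $\zeta$ each of the $J|\Gamma|+1$ terms has a radial limit not exceeding $\|\xi\|_\zeta^{2p}$, and (d) follows.
\end{proof}

We shall use the following case of \cite[Theorem 1.2]{Bern09}, in which the fibration is trivial.

\begin{thm}[Berndtsson]\label{thm:B}
Let $E$ be a holomorphic line bundle on a compact K\"ahler manifold $Y$. Let $e^{-\Psi(\tau,y)}$ be a smooth metric on its pull-back to $\D\times Y$, whose local weights $\Psi$ are plurisubharmonic in $(\tau,y)$. Then the trivial vector bundle over $\D$ with fibre $H^0(Y,K_Y\otimes E)$ and norms $\|s\|_\tau^2=\int_Y|s|^2e^{-\Psi(\tau,\cdot)}$ has semipositive curvature.
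\end{thm}

\begin{lemma}\label{lem:subh}
Under the hypotheses of Theorem~\ref{thm:main}, let $U$ be a smooth real function on $\D\times X^N$ such that each $U(\tau,\cdot)$ is symmetric and
\begin{equation}\label{eq:U}
\ddb U+\rho\sum_{i=1}^N\FS(x_i)\ge0\quad\text{on }\D\times X^N .
\end{equation}
Then
\[
\mathcal L(\tau)=-\log\int e^{-U(\tau,\cdot)}\,d\mu_\beta
\]
is subharmonic in $\D$.
\end{lemma}

\begin{proof}
We divide the argument into three steps.

\noindent\textit{Step 1: A smooth family of metrics.}
Let $Y=X^N$ and $E=(L\otimes K_X^{-1})^{\boxtimes N}$, so that
\[
H^0(Y,K_Y\otimes E)=H^0(X^N,L^{\boxtimes N})=H^0(X,L)^{\otimes N}.
\]
For $\eta>0$, we equip this space with the norms
\[
\|s\|_{\tau,\eta}^2=\int_{X^N}\|s\|^2\big(\|S\|^2+\eta\big)^{\beta/2-1}e^{-U(\tau,\cdot)}\,dV^{\otimes N}.
\]
They are the norms in Theorem~\ref{thm:B} for the smooth metric on $E$ with local weights
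\[
\Psi=\Big(1-\frac\beta2\Big)\log\Big(|S|^2+\eta\,e^{\sum_i\phi(x_i)}\Big)+\sum_{i=1}^N\Big(\frac\beta2\phi(x_i)+\chi(x_i)\Big)+U .
\]
The first term is plurisubharmonic because $\beta\le2$ and $\Theta\ge0$. The sum of the remaining terms is plurisubharmonic by \eqref{eq:curv} and \eqref{eq:U}. Hence the bundle over $\D$ has semipositive curvature.

\noindent\textit{Step 2: Splitting off the determinant.}
The weight in $\|\cdot\|_{\tau,\eta}$ is symmetric, so the permutations of the tensor factors are unitary for every $\tau$. Consequently, the antisymmetrization operator, which does not depend on $\tau$, is an orthogonal projection in every fibre. Its range is $\bigwedge^NH^0(X,L)=\C S$. The bundle is therefore the holomorphic and orthogonal direct sum of the line bundle spanned by $S$ and of the kernel of this projection. The curvature of such a sum is the direct sum of the curvatures, so the line bundle is semipositive. This means that $\tau\mapsto-\log\|S\|_{\tau,\eta}^2$ is subharmonic.

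\noindent\textit{Step 3: Removing the regularization.}
As $\eta$ decreases to $0$, these functions decrease to the continuous function $\mathcal L-\log Z_\beta$, by monotone convergence. Thus $\mathcal L$ is subharmonic.
\end{proof}

\section{Proof of the main results}
\label{sec:proofs}

We use the Kantorovich duality in the form of \cite[Theorem 1.3]{Vil03}. On a compact metric space, the optimal transport cost between $\nu_0$ and $\nu_1$ for a lower semicontinuous cost function with values in $[0,+\infty]$ equals the supremum of $\int f\,d\nu_0+\int g\,d\nu_1$ over the continuous $f,g$ such that $f(x)+g(y)$ does not exceed the cost.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We start with \eqref{eq:dual}. Let $f,g$ be as in the statement.

\noindent\textit{Step 1: The Segre embedding.}
We identify $(\C^{m+1})^{\otimes N}$ with $\C^M$, and we let $\Gamma$ be the group of permutations of the factors. For $x\in X^N$, the unit vector $\xi(x)=\hat x_1\otimes\dots\otimes\hat x_N$ is defined up to a unimodular constant, and
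\[
|\langle\xi(x),\xi(y)\rangle|=e^{-c_N(x,y)/2}\le e^{-f(x)/2\rho}\,e^{-g(y)/2\rho}.
\]
Let $\|\cdot\|_+$ be the norm whose unit ball is the closed absolutely convex hull of the vectors $e^{f(x)/2\rho}\xi(x)$, $x\in X^N$, and of the Euclidean ball of radius $e^{-\max g/2\rho}$. It is $\Gamma$-invariant because $f$ is symmetric. By its definition and by the previous inequality,
\begin{equation}\label{eq:norms}
\rho\log\|\xi(x)\|_+^2\le-f(x),\qquad \rho\log\|\xi(y)\|_-^2\le-g(y).
\end{equation}

\noindent\textit{Step 2: The mean value inequality.}
Given $\varepsilon>0$, let $\Phi$ be as in Lemma~\ref{lem:Phi}, and put $U(\tau,x)=\rho\,\Phi(\tau,\xi(x))$. By (a) and (b), this function is well defined, symmetric in $x$ and bounded. If $v_i(x_i)\in\C^{m+1}\setminus\{0\}$ are local holomorphic representatives of the points $x_i$, then
\[
U+\rho\sum_i\log|v_i|^2=\rho\,\Phi(\tau,v_1\otimes\dots\otimes v_N)
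\]
is smooth and plurisubharmonic. So \eqref{eq:U} holds, and Lemma~\ref{lem:subh} gives
\[
\mathcal L(0)\le\int_\T\mathcal L(r\zeta),\qquad 0<r<1 .
\]
By (c), we have $\mathcal L(0)\ge-\rho\varepsilon$. By (d), \eqref{eq:norms} and bounded convergence,
\[
\lim_{r\to1}\mathcal L(r\zeta)\le\rho\varepsilon-\log\int e^f\,d\mu_\beta
\]
for almost every $\zeta$ in the upper half of $\T$. The same holds in the lower half with $g$ in place of $f$. As $\mathcal L$ is bounded, we conclude that
\[
-\rho\varepsilon\le\rho\varepsilon-\frac12\log\int e^f\,d\mu_\beta-\frac12\log\int e^g\,d\mu_\beta .
\]
Letting $\varepsilon\to0$, we obtain \eqref{eq:dual}.

\noindent\textit{Step 3: The transport inequality.}
Let $f,g$ be arbitrary continuous functions with $f(x)+g(y)\le\rho\,c_N(x,y)$. The cost $c_N$ does not change when the same permutation is applied to $x$ and $y$. Hence the averages $\tilde f,\tilde g$ of $f,g$ over all permutations satisfy the same constraint. Using the symmetry of $\nu_0,\nu_1$, the variational inequality for the entropy and \eqref{eq:dual}, we get
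\begin{align*}
\int f\,d\nu_0+\int g\,d\nu_1&=\int\tilde f\,d\nu_0+\int\tilde g\,d\nu_1\\
&\le H(\nu_0|\mu_\beta)+\log\int e^{\tilde f}d\mu_\beta+H(\nu_1|\mu_\beta)+\log\int e^{\tilde g}d\mu_\beta\\
&\le H(\nu_0|\mu_\beta)+H(\nu_1|\mu_\beta).
\end{align*}
The Kantorovich duality now gives \eqref{eq:transport}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:T2}]
By compactness, there are $a,b>0$ such that $\Theta\ge4a\,\FS$ and $\Ric(dV)\ge-b\,\FS$ on $X$. The curvature of $L^k$ is $k\Theta$. Thus
\begin{equation}\label{eq:rhok}
\text{\eqref{eq:curv} holds for $L^k$ with }\rho=a\beta k,\quad\text{provided that }\beta k\ge b/a .
\end{equation}
Since $X$ is a compact connected submanifold of $\CP^m$, the geodesic distance of $\Theta$ is at most $Ad$ for some constant $A$. Therefore $W_2^2\le A^2\mathcal T_{N_k}$, and it suffices to apply \eqref{eq:transport} with $\nu_0=\nu$ and $\nu_1=\mu_{k,\beta}$.
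\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:conc}]
We may assume that $\int F\,d\mu_\beta=0$. If $F$ is $1$-Lipschitz and $\lambda\ge0$, then
\[
\lambda F(x)-\lambda F(y)-\frac{\lambda^2}{4\rho}\le\rho\,d_N(x,y)^2\le\rho\,c_N(x,y).
\]
By Jensen's inequality, $\int e^{-\lambda F}d\mu_\beta\ge1$. So \eqref{eq:dual} gives $\int e^{\lambda F}d\mu_\beta\le e^{\lambda^2/4\rho}$, and \eqref{eq:conc} follows from Markov's inequality with $\lambda=2\rho t$.

If $F$ is smooth, we apply \eqref{eq:dual} to $f=\lambda F$ and to the continuous symmetric function
\[
g(y)=\min_{x\in X^N}\big\{\rho\,d_N(x,y)^2-\lambda F(x)\big\}.
\]
As $\lambda\to0$, the minimum is attained at distance $O(\lambda)$ from $y$. In normal coordinates $v$ of $X^N$ centered at $y$, we have $d_N^2=|v|^2+O(|v|^3)$ and $F=F(y)+\nabla F(y)\cdot v+O(|v|^2)$. Hence, uniformly on $X^N$,
\[
g=-\lambda F-\frac{\lambda^2}{4\rho}|\nabla F|^2+O(\lambda^3).
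\]
Then \eqref{eq:dual} reads
\[
1+\lambda^2\int\Big(F^2-\frac1{4\rho}|\nabla F|^2\Big)d\mu_\beta+O(\lambda^3)\le1,
\]
which proves \eqref{eq:poincare}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
We write $N=N_k$, and $s_1,\dots,s_N$ denotes the orthonormal basis of $H^0(X,L^k)$. The constant $C$ may change from line to line. Each marginal of $\mu_{k,2}$ equals $\sigma_k=\frac1N\sum_j\|s_j\|^2dV$. The first term of the Tian--Catlin--Zelditch expansion of the Bergman kernel \cite[Theorem 4.1.1]{MM07} gives $N\asymp k^n$ and $\sigma_k=(1+O(1/k))\sigma$ uniformly on $X$. Since $X$ has finite diameter,
\begin{equation}\label{eq:bias}
W_2(\sigma_k,\sigma)^2\le C/k .
\end{equation}
Let $q(x,y)=1-|\langle\hat x,\hat y\rangle|^2$. This function is smooth and $q\le c$. Moreover, $\sqrt q$ is the chordal distance, which on $X$ is comparable to the geodesic distance of $\Theta$. We take $a,b$ as in \eqref{eq:rhok} and $k\ge b/a$, and we fix continuous functions $u,v$ on $X$ with $u(x)+v(y)\le a\,q(x,y)$.

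\noindent\textit{Step 1: A semiconvex weight.}
We regularize $u$ by a sup-convolution, as in \cite{LL86}:
\[
w(x)=\max_{z\in X}\{u(z)-2a\,q(x,z)\}.
\]
Then $w$ is continuous and $w\ge u$. From $q(z,y)\le2q(x,z)+2q(x,y)$ we get $w(x)+v(y)\le2a\,q(x,y)$. By \eqref{eq:rhok}, we can apply \eqref{eq:dual} with $\beta=2$ and $\rho=2ak$ to the functions $k\sum_iw(x_i)$ and $k\sum_iv(y_i)$. Together with Jensen's inequality, this yields
\begin{equation}\label{eq:gram}
D:=\int e^{k\sum_iw(x_i)}\,d\mu_{k,2}\le\exp\Big(-kN\int v\,d\sigma_k\Big).
\end{equation}

\noindent\textit{Step 2: A pointwise bound for sections.}
We claim that, for large $k$ and with constants independent of $u$,
\begin{equation}\label{eq:submean}
\|s(x)\|^2e^{kw(x)}\le Ck^n\int_X\|s\|^2e^{kw}\,dV,\qquad s\in H^0(X,L^k),\ x\in X .
\end{equation}
We use a fixed finite family of coordinate charts that trivialize $L$, such that every point is the center of a coordinate ball of a fixed radius in one of them. Let $z$ attain the maximum in the definition of $w(x)$, and let $\psi=\phi+2a\,q(\cdot,z)-u(z)$. Then $\phi-w\le\psi$, with equality at $x$, and the second derivatives of $\psi$ are bounded independently of $u$ and $z$. So there is a complex linear form $\ell$ such that
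\[
(\phi-w)(y)\le(\phi-w)(x)+2\Re\ell(y-x)+C|y-x|^2 .
\]
On the ball $|y-x|\le k^{-1/2}$ we obtain
\[
\|s(y)\|^2e^{kw(y)}\ge e^{-C}\,\big|s(y)e^{-k\ell(y-x)}\big|^2e^{-k(\phi-w)(x)} .
\]
The right-hand side is plurisubharmonic in $y$, and averaging over this ball proves \eqref{eq:submean}.

\noindent\textit{Step 3: Hadamard's inequality.}
We now compare the determinant with its weighted $L^2$ norm, in the spirit of \cite{BB10}. By Andr\'eief's identity, $D$ is the Gram determinant of $s_1,\dots,s_N$ in $L^2(e^{kw}dV)$. Let $t_1,\dots,t_N$ be an orthonormal basis of $H^0(X,L^k)$ for this scalar product. By \eqref{eq:submean}, $\sum_j\|t_j\|^2\le Ck^ne^{-kw}\le Ck^ne^{-ku}$. Hence, by Hadamard's inequality and \eqref{eq:gram},
\begin{align*}
\|S_k(x)\|^2&=D\,\big\|\det\big(t_j(x_i)\big)\big\|^2\le D\prod_{i=1}^N\sum_{j=1}^N\|t_j(x_i)\|^2\\
&\le(Ck^n)^N\exp\Big(-kN\Big(\int u\,dm_x+\int v\,d\sigma_k\Big)\Big).
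\end{align*}
We optimize over $u$ and $v$. By the Kantorovich duality for the cost $a\,q$, the sum of the two integrals can be replaced by $W_2(m_x,\sigma_k)^2/C$. By \eqref{eq:bias},
\[
W_2(m_x,\sigma_k)^2\ge\tfrac12W_2(m_x,\sigma)^2-C/k .
\]
Finally, $(Ck^n)^N\le N!\,e^{C'N}$, because $N\asymp k^n$ and $N!\ge(N/e)^N$. The theorem follows.
\end{proof}

\section{Quantitative estimates for the empirical measure}
\label{sec:empirical}

We first describe the size and the fluctuations of $W(x)=W_2(m_x,\sigma)$.

\begin{cor}\label{cor:rate}
Let $L$ be positive. There are $C,k_0>0$ such that for all $k\ge k_0$ and all $\beta>0$,
\begin{equation}\label{eq:rate}
\frac1{Ck}\le\int W^2\,d\mu_{k,\beta}\le\frac Ck\max\Big\{1,\frac2\beta\Big\},
\end{equation}
and every Fekete configuration $x$ satisfies $1/(Ck)\le W(x)^2\le C/k$. If moreover $\beta\le2$ and $\beta k\ge C$, then
\begin{equation}\label{eq:fluct}
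\mu_{k,\beta}\Big(\Big|W-\int W\,d\mu_{k,\beta}\Big|\ge t\Big)\le2e^{-\beta kN_kt^2/C},\qquad t\ge0 .
\end{equation}
\end{cor}

\begin{proof}
Write $N=N_k$. If $\varepsilon>0$ is small, any $N$ balls of radius $\varepsilon k^{-1/2}$ cover at most half of the mass of $\sigma$. Therefore $W^2\ge\varepsilon^2/2k$ everywhere, which gives the lower bounds.

Let $C_0$ be the constant in Theorem~\ref{thm:stab} and $P=\|S_k\|^2/N!$. Then $\int P\,dV^{\otimes N}=1$ and $P\le e^{C_0N}$. At a Fekete configuration $P\ge1$, and so $W^2\le C_0^2/k$. If $\beta\ge2$, then $\int P^{\beta/2}dV^{\otimes N}\ge1$ by Jensen's inequality. If $\beta\le2$, then $P^{\beta/2}\ge e^{-(1-\beta/2)C_0N}P$, and the same integral is at least $e^{-(1-\beta/2)C_0N}$. In both cases Theorem~\ref{thm:stab} gives
\[
\int\exp\Big(\frac{\beta kN}{2C_0}W^2\Big)d\mu_{k,\beta}\le\exp\big(C_0N\max\{1,\beta/2\}\big),
\]
and \eqref{eq:rate} follows from Jensen's inequality.

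Finally, matching $x_i$ with $y_i$ shows that $|W(x)-W(y)|\le AN^{-1/2}d_N(x,y)$, with $A$ as in the proof of Theorem~\ref{thm:T2}. So \eqref{eq:fluct} is a consequence of \eqref{eq:conc} and \eqref{eq:rhok}.
\end{proof}

For the spherical ensemble, $W$ is thus of order $N^{-1/2}$, while its fluctuations are $O(N^{-1})$.

Letting $k\to\infty$ in Theorem~\ref{thm:main}, we also obtain an inequality for the logarithmic energy on the sphere,
\[
I(\nu)=\iint\log\frac1{\sin d(x,y)}\,d\nu(x)\,d\nu(y).
\]
The uniform measure $\sigma$ has $I(\sigma)=1/2$, since $\sin^2d$ is uniformly distributed in $[0,1]$ under $\sigma\otimes\sigma$. Inequalities of this kind for $W_1$ appear in \cite{CHM18,GZ19}.

\begin{cor}\label{cor:energy}
Any two probability measures $\nu_0,\nu_1$ on $\CP^1$ satisfy
\[
\mathcal T_1(\nu_0,\nu_1)\le I(\nu_0)+I(\nu_1)-2I(\sigma).
\]
\end{cor}

\begin{proof}
Assume first that both measures have bounded densities. Take $L=\mathcal O(k)$ and $\beta=2$, so that $N=k+1$ and $\rho=N+1$. The density of $\mu_2$ with respect to $\sigma^{\otimes N}$ is $Z^{-1}\prod_{i<j}\sin^2d(x_i,x_j)$. The monomials are orthogonal, so Andr\'eief's identity and Stirling's formula give
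\[
Z=N!\prod_{j=0}^k\frac1{N\binom kj},\qquad \log Z=-\frac{N^2}2+o(N^2).
\]
Hence, for $l=0,1$,
\[
H(\nu_l^{\otimes N}|\mu_2)=NH(\nu_l|\sigma)+N(N-1)I(\nu_l)+\log Z=N^2\big(I(\nu_l)-I(\sigma)+o(1)\big).
\]
On the other hand, $\mathcal T_N(\nu_0^{\otimes N},\nu_1^{\otimes N})\ge N\mathcal T_1(\nu_0,\nu_1)$. We divide \eqref{eq:transport} by $N^2$ and let $N\to\infty$.

In the general case we average $\nu_0$ and $\nu_1$ over small rotations. This does not increase $I$, which is convex and rotation invariant, and we conclude by the lower semicontinuity of $\mathcal T_1$.
\end{proof}

\section{Sharpness}
\label{sec:sharp}

Throughout this section $X=\CP^n$ and $L=\mathcal O(k)$, with the invariant metric and volume, and $\rho$ is given by \eqref{eq:rho}. The extremal measures come from projective transformations.

\begin{prop}\label{prop:sharp}
For every $n\ge1$, $k\ge0$ and $0<\beta\le2$, there are symmetric probability measures $\nu_0,\nu_1$ for which the two sides of \eqref{eq:transport} are equal, positive and finite.
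\end{prop}

\begin{proof}
For $B\in SL(n+1,\C)$, let $f_B(x)=-\rho\sum_i\log|B\hat x_i|^2$. The action of $B$ on the homogeneous polynomials of degree $k$ has determinant one, so
\[
\|S(Bx_1,\dots,Bx_N)\|=\|S(x)\|\prod_i|B\hat x_i|^{-k}.
\]
The Jacobian of $x_i\mapsto Bx_i$ with respect to $dV$ is $|B\hat x_i|^{-2(n+1)}$. A change of variables then shows that $e^{f_B}\mu_\beta$ is a probability measure.

Let $B$ be positive definite and different from the identity, and put $\nu_0=e^{f_B}\mu_\beta$ and $\nu_1=e^{f_{B^{-1}}}\mu_\beta$. Since $|\langle\hat x_i,\hat y_i\rangle|\le|B\hat x_i|\,|B^{-1}\hat y_i|$, we have $f_B(x)+f_{B^{-1}}(y)\le\rho\,c_N(x,y)$. Therefore
\[
\rho\,\mathcal T_N(\nu_0,\nu_1)\ge\int f_B\,d\nu_0+\int f_{B^{-1}}\,d\nu_1=H(\nu_0|\mu_\beta)+H(\nu_1|\mu_\beta).
\]
The right-hand side is finite and positive, because both functions are bounded and not constant. Theorem~\ref{thm:main} gives the opposite inequality.
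\end{proof}

The symmetry cannot be dropped. Otherwise \eqref{eq:poincare} would hold for $F(x)=u(x_1)$, where $u$ is any smooth function on $\CP^n$. The law of $x_1$ is $dV$ for every $k$, while $\rho\to\infty$ as $k\to\infty$, and this would force $u$ to be constant.

Theorem~\ref{thm:main} does not extend to all $\beta$ either. Let $n=k=1$ and $\alpha=\beta/2$, so that $N=2$ and $\rho=\alpha+2$. The variable $t=\sin^2d(x_1,x_2)$ has density $(\alpha+1)t^\alpha$ on $[0,1]$. Let $u$ be a real spherical harmonic of degree two with $\int u^2dV=1$, and let $F=u(x_1)+u(x_2)$. As $\CP^1$ is a sphere of radius $1/2$, we have $\int|\nabla F|^2d\mu_\beta=48$. By the Funk--Hecke formula,
\[
\Var_{\mu_\beta}(F)=2+2(\alpha+1)\int_0^1(1-6t+6t^2)\,t^\alpha\,dt=4-\frac{12(\alpha+1)}{(\alpha+2)(\alpha+3)} .
\]
Consequently,
\[
\Var_{\mu_\beta}(F)-\frac1{4\rho}\int|\nabla F|^2\,d\mu_\beta=\frac{4(\alpha-3)}{\alpha+3},
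\]
and \eqref{eq:poincare}, hence also \eqref{eq:dual}, fails for $\beta>6$. Since the variance tends to $4$ as $\beta\to\infty$, no fixed multiple of $\rho$ works for all $\beta$.

\section{Ensembles with negative exponent}
\label{sec:negative}

Negative values of $\beta$, for which the particles attract each other, appear in the probabilistic approach to K\"ahler--Einstein metrics \cite{Ber18}. Our inequality covers them whenever the ensemble is defined.

\begin{thm}\label{thm:neg}
Theorem~\ref{thm:main} and Proposition~\ref{prop:conc} hold for every real $\beta\le2$ such that $Z_\beta<\infty$ and \eqref{eq:curv} is satisfied.
\end{thm}

\begin{proof}
The value of $\beta$ enters only in Lemma~\ref{lem:subh}. Step 1 of its proof uses that $1-\beta/2\ge0$. Step 3 uses that $\|S\|^2(\|S\|^2+\eta)^{\beta/2-1}$ increases almost everywhere to the integrable function $\|S\|^\beta$. Both facts remain true.
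\end{proof}

For instance, let $X$ be a Fano manifold with $\Ric(dV)>0$, and let $L=K_X^{-k}$ carry the metric induced by $dV$. If $\beta=-2\gamma/k$ with $0\le\gamma<1$, the left-hand side of \eqref{eq:curv} is $(1-\gamma)\Ric(dV)$. Thus, as soon as $Z_\beta$ is finite, every symmetric probability measure $\nu$ satisfies
\[
W_2(\nu,\mu_\beta)^2\le\frac C{1-\gamma}\,H(\nu|\mu_\beta),
\]
where $W_2$ refers to the metric $\Ric(dV)$, and $C$ depends neither on $k$ nor on the size of $Z_\beta$. By \eqref{eq:poincare}, the variance of $\int u\,dm_x$ is $O(1/N)$ for each smooth $u$. Hence, for fixed $\gamma$, every limit of the law of the empirical measure as $k\to\infty$ is concentrated at a single measure. It is conjectured in \cite{Ber18} that, under a stability hypothesis, this measure solves the corresponding twisted K\"ahler--Einstein equation. Our argument does not identify the limit.

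\end{document}
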